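\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Ex{\mathbb E}
\def\Prob{\mathbb P}
\def\hd{{\dim_{\mathcal H}}}
\def\tr{\operatorname{tr}}
\def\Id{\mathbf 1}

\title[Graphs inside sets of dimension $d/2+O(1)$]{On necklaces, simplices and graphs of bounded degree inside sets of dimension $d/2+O(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for each $\Delta$ there is a constant $C(\Delta)$, independent of $d$, with the following property. If $E\subset\R^d$ is compact and $\hd(E)>\frac d2+C(\Delta)$, then there is an interval $I$ such that $E$ contains a copy of every finite graph of maximum degree $\Delta$, with arbitrarily prescribed edge lengths from $I$. By an example of M\'ath\'e, the term $\frac d2$ cannot be lowered. For large $d$ the thresholds are explicit: $\frac d2+7$ for equilateral triangles, $\frac d2+11$ for necklaces of all lengths, odd or even, $\frac d2+4k-1$ for regular $k$-simplices, and $\frac d2+4\Delta^2$ in general.
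\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem of geometric measure theory is to find the Hausdorff dimension that forces a compact set $E\subset\R^d$ to contain a given pattern of distances. Falconer's conjecture, that the distance set of $E$ has positive measure if $\hd(E)>\frac d2$, was recently proved in \cite{OAI}; see also \cite{ILLLR}. Mattila and Sj\"olin \cite{MS} showed that the distance set contains an interval if $\hd(E)>\frac{d+1}2$. Patterns in which several distances must be exactly equal, such as equilateral triangles, are much less well understood. In the plane, Maga \cite{Maga} constructed sets of full dimension without equilateral triangles, and others without rhombuses. In general dimension one has the following obstruction, a special case of the main theorem of \cite{Mat}.

\begin{theorem}[M\'ath\'e \cite{Mat}]\label{mathe}
There is a compact set in $\R^d$ of Hausdorff dimension $\frac d2$ that contains no three distinct points with $|x-y|=|y-z|$.
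\end{theorem}

For bipartite patterns there are positive results within a bounded distance of $\frac d2$. Chains and trees of constant gap occur above dimension $\frac{d+1}2$ \cite{BIT,IT}. A \emph{$k$-necklace of constant gap $t$} is a cycle of $k$ points in which consecutive points are at distance $t$.

\begin{theorem}[Greenleaf, Iosevich and Pramanik \cite{GIP}]
If $d\ge4$, $k$ is even and $\hd(E)>\frac{d+3}2$, then $E$ contains a $k$-necklace of constant gap $t$ for every $t$ in some open interval.
\end{theorem}

McDonald \cite{McD} treats general bipartite graphs in Ahlfors--David regular sets. In \cite{GIP} and \cite{McD} the lower bound on the number of configurations comes from the Cauchy--Schwarz inequality or from extremal graph theory. Neither tool applies to an odd cycle, and the case of odd $k$ is posed as a problem in \cite{GIP}.

For patterns that are not bipartite, the known thresholds are close to $d$. Iosevich and Liu \cite{IL} found equilateral triangles, and Iosevich and Magyar \cite{IM} found simplices and more general distance graphs, in sets whose dimension exceeds a non-explicit number smaller than $d$. Borges, Foster, Ou, Palsson and Romero Acosta \cite{BFOPR} proved that the edge-length vectors of a $k$-degenerate graph have positive measure above dimension $\frac{d+k}2$. This gives no information about equal lengths, which form a null set. Over finite fields much more is known.

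\begin{theorem}[Iosevich and Parshall \cite{IP}]\label{ip}
Let $q$ be odd and let $A\subset\mathbb F_q^d$ with $|A|\ge12n^2q^{\frac{d-1}2+\Delta}$. Then $A$ contains a copy of every graph with $n$ vertices and maximum degree $\Delta$, with arbitrarily prescribed non-zero edge lengths.
\end{theorem}

Iosevich and Magyar \cite{IM} observe that such results suggest explicit exponents in $\R^d$, but that a different approach to the lower bounds would be needed. The difficulty is the main term. Over $\mathbb F_q$ it comes from the zero frequency and is visibly positive. In $\R^d$ it depends on the shape of $E$ at coarse scales, about which the dimension says little.

In this paper we prove a Euclidean counterpart of Theorem \ref{ip}. We localize a Frostman measure by a Gaussian weight whose center, scale and shape solve an extremal problem. In high dimensions, extremality forces the squared distances between random points to obey a local central limit theorem. The main term is then a Gaussian density, which is positive for every graph.

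\section{Statement of Results}

\begin{definition}
Let $G=(\mathcal V,\mathcal E)$ be a finite simple graph and let $\vec t=(t_e)_{e\in\mathcal E}$ be positive numbers. The set $E$ \emph{contains $G$ with gaps $\vec t$} if there are distinct points $x^v\in E$, $v\in\mathcal V$, with $|x^v-x^w|=t_{vw}$ for all $vw\in\mathcal E$.
\end{definition}

\begin{definition}
A set of disjoint edges is an \emph{induced matching} if no other edge joins two of their endpoints. The \emph{strong chromatic index} $\chi_s(G)$ is the least number of induced matchings into which $\mathcal E$ can be partitioned.
\end{definition}

\begin{remark}\label{greedy}
If $G$ has maximum degree $\Delta$, then $\Delta\le\chi_s(G)\le2\Delta^2-2\Delta+1$, the second bound by greedy coloring. In particular $\chi_s(G)\le5$ for every cycle.
\end{remark}

\begin{theorem}\label{main}
For all integers $D,k\ge1$ there are numbers $d_0(D)$ and $d_1(k)$ such that the following holds for every compact set $E\subset\R^d$.

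i) Suppose that $d\ge d_0(D)$ and $\hd(E)>\frac d2+2D+1$. Then there is a non-empty open interval $I\subset(0,\infty)$ such that $E$ contains every finite graph $G$ with $\chi_s(G)\le D$, with all gaps $\vec t\in I^{\mathcal E}$.

ii) Suppose that $d\ge d_1(k)$ and $\hd(E)>\frac d2+4k-1$. Then there is a non-empty open interval $I\subset(0,\infty)$ such that $E$ contains the complete graph on $k+1$ vertices with all gaps $\vec t\in I^{\mathcal E}$. In particular, $E$ contains a regular $k$-simplex of side $t$ for every $t\in I$.
\end{theorem}

\begin{remark}
In part (i), neither $d_0$ nor $I$ depends on the number of vertices. For large $d$, dimension greater than $\frac d2+11$ therefore gives non-degenerate necklaces of all lengths $k\ge3$ at once. Dimension greater than $\frac d2+7$ gives equilateral triangles, and dimension greater than $\frac d2+4\Delta^2$ gives all graphs of maximum degree $\Delta$.
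\end{remark}

Let $s(G,d)$ be the supremum of the dimensions of the compact sets in $\R^d$ that contain no copy of $G$ with all gaps equal.

\begin{corollary}\label{cor}
For every $\Delta\ge2$ there is a constant $C(\Delta)$ such that, for all $d$ and all finite graphs $G$ of maximum degree $\Delta$,
$$\frac d2\le s(G,d)\le\frac d2+C(\Delta).$$
\end{corollary}

\begin{proof}
The lower bound is Theorem \ref{mathe}. For the upper bound, take $D$ from Remark \ref{greedy} and $C(\Delta)=\max(2D+1,d_0(D)/2)$. If $d<d_0(D)$, the bound exceeds $d$ and is trivial.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Preliminary calculations}

Fix an integer $K\ge3$ and a compact set $E$ with $\hd(E)>s:=\frac d2+K$. We take $K=2D+1$ for part (i) and $K=4k-1$ for part (ii). Throughout, $d$ is large in terms of $K$. The positive constants $c,C$ depend only on $K$, and $o(1)$ tends to zero as $d\to\infty$ at a rate independent of $E$. We write $\Id$ for the identity matrix and $\|A\|$ for the Hilbert--Schmidt norm.

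For a probability measure $\nu$ and a bounded kernel $H$, put
$$\|H\|_\nu=\sup_{|f|,|g|\le1}\Big|\iint f(x)g(y)H(x,y)\,d\nu(x)\,d\nu(y)\Big|.$$
The following proposition is the core of the paper. It is proved in Sections 3.1--3.3.

\begin{proposition}\label{core}
After a translation and a dilation of $E$, there are a non-atomic probability measure $\nu$ on $E$ and a number $\sigma>0$ with $cd\le\sigma^2\le Cd$ such that, with $\rho(\tau)=\|e^{i\tau x\cdot y}\|_\nu$,
\begin{enumerate}[(a)]
\item $|x|^2$ has mean at least $d/2$ and variance at most $Cd$ with respect to $\nu$;
\item $\|e^{iu\,x\cdot y/\sigma}-e^{-u^2/2}\|_\nu=o(1)$, uniformly for $u$ in compact subsets of $\R$;
\item $\rho(\tau)\le|\tau|^{-K/2}$ for all $\tau\neq0$;
\item $\rho(\tau)\le C\exp\big(-c\min(\tau^2d,d^{1/10})\big)$ for $|\tau|\le d^K/2$.
\end{enumerate}
\end{proposition}

We use three standard inequalities; see \cite{BLM}. Let $\Gamma$ be a centered Gaussian vector with covariance $t\Id$. The Poincar\'e inequality is $\operatorname{Var}F(\Gamma)\le t\,\Ex|\nabla F(\Gamma)|^2$. Gaussian concentration says that $\Prob(\operatorname{dist}(\Gamma,\mathcal A)\ge r)\le e^{-r^2/2t}$ whenever $\Prob(\Gamma\in\mathcal A)\ge\frac12$. The entropy inequality says that $\Ex'\phi\le h+\log\Ex e^\phi$ if $\Prob'$ has relative entropy $h$ with respect to $\Prob$.

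A random vector $Y$ in $\R^j$ is \emph{$\alpha$-subgaussian} if $\Ex e^{z\cdot Y}\le e^{\alpha|z|^2/2}$ for all $z$. Averaging over a Gaussian $z$ then gives
\begin{equation}\label{subg}
\Ex e^{\lambda|Y|^2/2}\le(1-\lambda\alpha)^{-j/2}\quad(0\le\lambda<1/\alpha),\qquad\Prob(|Y|^2>4\alpha j)\le e^{-j/2}.
\end{equation}

We now construct $\nu$. Iosevich and Magyar \cite{IM}, following a suggestion of Petridis, normalize a Frostman measure by passing to a ball of nearly maximal density. We maximize over anisotropic Gaussians instead. The determinant in the weight below is in the spirit of Oberlin's affine dimension \cite{Ob}.

By Frostman's lemma, $E$ supports a probability measure $\mu$ with $\mu(B(x,r))\le C_\mu r^{s'}$ for some $s'>s$. Put $\gamma=1/100$. Fix a $C^2$ function $\Phi$ with $\Phi(0)=0$, $0\le\Phi''\le2$, $\Phi'=\gamma$ on $(-\infty,K\log d]$ and $\Phi'=1$ on $[K\log d+1,\infty)$. For a positive definite matrix $Q$ with eigenvalues $q_i$, define
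$$m(Q)=\frac{\tr Q}d,\qquad\kappa(Q)=m(Q)\,m(Q^{-1})=\frac1{d^2}\sum_{i,j}\frac{q_i}{q_j}\ge1,$$
$$W(Q)=\frac{(\det Q)^{1/4}}{m(Q^{-1})^{K/2}}\,e^{-d\,\Phi(\log\kappa(Q))},\qquad Z(Q,w)=\int e^{-\frac12(x-w)\cdot Q(x-w)}\,d\mu(x).$$

If $\lambda$ and $R\lambda$ are the extreme eigenvalues of $Q$, then $\kappa(Q)\ge R/d^2$. Up to a constant depending on $d$ and $\mu$, the product $W(Q)Z(Q,w)$ is therefore at most $\lambda^{s/2}R^{-3d/4}\min(1,\lambda^{-s'/2})$. It also tends to zero as $|w|\to\infty$, locally uniformly in $Q$. Hence it attains its maximum.

Since $W$ is homogeneous, we may translate and dilate $E$ so that the maximum is at a point $(Q,0)$ with $m(Q^{-1})=1$. This $Q$ is now fixed, and we use coordinates in which it is diagonal. Put
$$\kappa=\kappa(Q)=m(Q),\qquad a=Q^{-1},\qquad b=Q/\kappa,\qquad d\nu(x)=\frac{e^{-x\cdot Qx/2}}{Z(Q,0)}\,d\mu(x).$$
Note that $\tr a=\tr b=d$. Let $X=Q^{1/2}x$, where $x$ has law $\nu$. If $X'=Q^{1/2}y$, then $x\cdot y=X\cdot aX'$.

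For a symmetric matrix $A>-\Id$, put $Q_A=Q^{1/2}(\Id+A)Q^{1/2}$ and $\omega(A)=\log W(Q_A)-\log W(Q)$. Completing the square and using maximality, we obtain
\begin{equation}\label{ext}
\Ex\exp\big(v\cdot X-\tfrac12X\cdot AX\big)\le\exp\big(-\omega(A)+\tfrac12v\cdot(\Id+A)^{-1}v\big),\qquad v\in\R^d.
\end{equation}
In particular $X$ is $1$-subgaussian. So $\Ex X=0$, and $\Sigma:=\Ex XX^T$ satisfies $0\le\Sigma\le\Id$.

\begin{lemma}\label{moments}
We have $a,b\le51\cdot\Id$ and
\begin{equation}\label{Sigma}
\Sigma=\tfrac12\Id+\tfrac Kd\,a+2\Phi'(\log\kappa)\,(a-b).
\end{equation}
Moreover, for every symmetric $A$ with $\|A\|\le\frac12$,
\begin{equation}\label{HW}
\Ex\exp\tfrac12\big(X\cdot AX-\tr\Sigma A\big)\le C.
\end{equation}
\end{lemma}

\begin{proof}
We have $m(Q_A)=\kappa\,(1+\tr(bA)/d)$ and $m(Q_A^{-1})=\tr(a(\Id+A)^{-1})/d$. So the derivative of $\omega$ at $0$ is $A\mapsto\frac12\tr\Sigma_0A$, where $\Sigma_0$ is the right side of \eqref{Sigma}. For $v=0$, the inequality \eqref{ext} is an equality at $A=0$. The derivatives of its two sides therefore agree there, and $\Sigma=\Sigma_0$.

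At the smallest eigenvalue of $Q$ we have $b_i\le1\le a_i$, so $1\ge\Sigma_{ii}\ge\frac12+2\gamma(a_i-1)$. At the largest we have $a_i\le1\le b_i$, so $0\le\Sigma_{ii}\le1-2\gamma(b_i-1)$. This gives the bounds on $a$ and $b$.

Using these bounds, for $\|A\|\le\frac12$ we get
$$\log\frac{m(Q_A)}\kappa=\frac{\tr bA}d+O(1/d),\qquad\log m(Q_A^{-1})=-\frac{\tr aA}d+O(1/d),$$
and both quantities are $O(d^{-1/2})$. Also $\log\det(\Id+A)=\tr A+O(1)$. Since $\Phi'$ and $\Phi''$ are bounded, $\omega(A)=\frac12\tr\Sigma A+O(1)$. Now apply \eqref{ext} to $-A$.
\end{proof}

Since $\tr a^2\ge d\ge\tr ab$, formula \eqref{Sigma} gives $\Ex|x|^2=\tr a\Sigma\ge d/2$. By \eqref{HW} with $A=\pm a/(102\sqrt d)$, the variance of $|x|^2=X\cdot aX$ is at most $Cd$. This proves Proposition \ref{core}(a). We define $\sigma^2=\tr\big((a\Sigma)^2\big)$, so that $d/4\le\sigma^2\le51^2d$.

Let $\mathcal C$ be the set of matrices $(\alpha Q^2+\beta\Id)^{-1}$ with $\alpha,\beta\ge0$ not both zero. It is closed under multiplication by positive scalars and under the maps $A\mapsto A_\eta:=(A^{-1}+\eta\Id)^{-1}$, $\eta\ge0$.

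\begin{lemma}\label{sums}
Let $A\in\mathcal C$. Then $\kappa(Q_A)\le\kappa$ and $\omega(A)\ge\frac14\log\det(\Id+A)$. Let $T=N^{-1/2}\sum_{j=1}^n\pm X_j$, where the signs are fixed and the $X_j$ are independent copies of $X$, and put $\eta=n/N$. Then for all $y\in\R^d$,
\begin{equation}\label{chain}
\Ex e^{-\frac12(y-T)\cdot A(y-T)}\le\det(\Id+\eta A)^{-1/4}\,e^{-\frac12y\cdot A_\eta y}.
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $Q_A$ are $p(q_i)$, where $p(q)=q\,\frac{\alpha q^2+\beta+1}{\alpha q^2+\beta}$. Differentiation shows that $|qp'(q)/p(q)|\le1$. Hence $|\log(p(q_i)/p(q_j))|\le|\log(q_i/q_j)|$, and so $\kappa(Q_A)\le\kappa$. Also $m(Q_A^{-1})\le1$. This gives the bound on $\omega$.

For $n=1$, \eqref{chain} is \eqref{ext} with $A/N$ in place of $A$ and $v=\pm Ay/\sqrt N$. The general case follows by induction on $n$, because $(A_\eta)_{\eta'}=A_{\eta+\eta'}$ and $(\Id+\eta A)(\Id+\eta'A_\eta)=\Id+(\eta+\eta')A$.
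\end{proof}

\subsection{The central limit theorem}

For a function $f$ with values in $[\frac12,1]$, define
$$F(w)=F_f(w)=\log\frac{\Ex f(X)e^{w\cdot X}}{\Ex f(X)}-\frac12w\cdot\Sigma w.$$
One expects $F$ to be small in a uniformly random direction, as in the theorem of Diaconis and Freedman \cite{DF}. We need it to be small in directions drawn from an arbitrary subgaussian law.

\begin{lemma}\label{typical}
For every $\epsilon>0$ there is $c_\epsilon>0$ such that the following holds for all large $d$. If $1\le L\le d^{1/5}$ and $Y$ is an $(L/d)$-subgaussian vector in $\R^d$, then
$$\Prob\big(|F(Y)|>\epsilon L\big)\le e^{-c_\epsilon d}.$$
\end{lemma}

\begin{proof}
We first show that $F(0)=0$ and
\begin{equation}\label{Fbounds}
|F|+|\nabla F|^2+\|\nabla^2F\|\le C(1+|w|^2),\qquad\nabla^2F\ge-\Id.
\end{equation}
The ratio inside the logarithm lies in $[\frac12,2e^{|w|^2/2}]$, which bounds $F$. Let $\Ex_w$ denote expectation for the probability measure with density proportional to $f(X)e^{w\cdot X}$. Let $h$ be its relative entropy with respect to the law of $X$, and put $M_w=\Ex_wX$. Then
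$$\nabla F=M_w-\Sigma w,\qquad\nabla^2F=\Ex_wXX^T-M_wM_w^T-\Sigma\ge-\Id.$$
The entropy inequality for linear functions gives $|M_w|^2\le2h$, and by definition $h\le w\cdot M_w+\log2$. Thus $h\le C(1+|w|^2)$. The entropy inequality and \eqref{HW} give $\|\Ex_wXX^T-\Sigma\|\le4h+C$. This proves \eqref{Fbounds}.

Let $M\ge4$ be a constant to be chosen in terms of $\epsilon$. Let $\Gamma$ be a centered Gaussian vector, independent of $Y$, with covariance $t\Id$, where $t=ML/d$. Put $\widetilde F(w)=\Ex F(w+\Gamma)$. We use the heat equation, the bound $|\Delta F|\le\sqrt d\,\|\nabla^2F\|$, the Poincar\'e inequality and \eqref{Fbounds}. For $|w|\le3\sqrt L$ they give
$$|\widetilde F(w)-F(w)|\le\frac{C_ML^2}{\sqrt d},\qquad\operatorname{Var}F(w+\Gamma)+\Ex|\nabla F(w+\Gamma)-\nabla\widetilde F(w)|^2\le\frac{C_ML^3}d.$$
Both bounds are $o(1)$. Since $\nabla^2\widetilde F\ge-\Id$, for $|w|\le2\sqrt L$ and $|z|=\sqrt L$ we have
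$$\nabla\widetilde F(w)\cdot z\le\widetilde F(w+z)-\widetilde F(w)+L/2\le CL.$$
So there is a constant $C_1$, independent of $M$, such that for large $d$ and each $|w|\le2\sqrt L$,
\begin{equation}\label{noise}
\Prob\Big(|F(w+\Gamma)-F(w)|\le\tfrac14\epsilon L,\ \ |\nabla F(w+\Gamma)|\le C_1\sqrt L\Big)\ge\tfrac12.
\end{equation}

Inside the set where $|\nabla F|\le C_1\sqrt L$, let $\mathcal A$ be the part where $|F|\le\frac14\epsilon L$, and let $\mathcal B$ be the part where $|F|\ge\frac34\epsilon L$. For $z\in\mathcal A$ and $z'\in\mathcal B$, Taylor expansion about each of the two points and the bound $\nabla^2F\ge-\Id$ give
$$\tfrac12\epsilon L\le|F(z)-F(z')|\le C_1\sqrt L\,|z-z'|+\tfrac12|z-z'|^2.$$
Hence $\operatorname{dist}(\mathcal A,\mathcal B)\ge\delta\sqrt L$, where $\delta\in(0,1]$ depends on $\epsilon$ but not on $M$. Choose $M=4/\delta^2$. By \eqref{noise} with $w=0$ we have $\Prob(\Gamma\in\mathcal A)\ge\frac12$. Gaussian concentration then gives $\Prob(\Gamma\in\mathcal B)\le e^{-2d/M^2}$.

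The density of $Y+\Gamma$ with respect to the law of $\Gamma$ has second moment $\Ex e^{Y\cdot Y'/t}$, where $Y'$ is an independent copy of $Y$. By \eqref{subg},
$$\Ex e^{Y\cdot Y'/t}\le\Ex e^{L|Y|^2/(2dt^2)}\le(1-M^{-2})^{-d/2}\le e^{d/M^2}.$$
By Cauchy--Schwarz, $\Prob(Y+\Gamma\in\mathcal B)\le e^{-d/2M^2}$. Using \eqref{noise} once more, together with \eqref{subg}, we conclude that
$$\Prob(|F(Y)|>\epsilon L)\le\Prob(|Y|^2>4L)+2\,\Prob(Y+\Gamma\in\mathcal B)\le e^{-d/2}+2e^{-d/2M^2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}(b)]
By linearity it is enough to test against $f,g$ with values in $[\frac12,1]$. Let $X'$ be an independent copy of $X$, and put $\Psi(\zeta)=\Ex f(X)g(X')e^{\zeta X\cdot aX'/\sigma}$. For fixed real $\zeta$ and $Y=\zeta aX'/\sigma$,
$$\Psi(\zeta)=\Ex f(X)\cdot\Ex\Big[g(X')\exp\big(F_f(Y)+\tfrac12Y\cdot\Sigma Y\big)\Big].$$
The vector $Y$ is $(L/d)$-subgaussian with $L=C(1+\zeta^2)$. So $F_f(Y)\to0$ in probability as $d\to\infty$, by Lemma \ref{typical}. By \eqref{HW}, $X'\cdot a\Sigma aX'$ has mean $\sigma^2$ and variance $O(d)$, so $Y\cdot\Sigma Y\to\zeta^2$ in probability. The exponential is at most $2e^{|Y|^2/2}$, which is bounded in $L^2$ by \eqref{subg}. Therefore
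$$\Psi(\zeta)-e^{\zeta^2/2}\,\Ex f(X)\,\Ex g(X)\to0$$
along any sequence of data $(d,E,f,g)$ with $d\to\infty$. These functions of $\zeta$ are entire. They are locally uniformly bounded, because $|\Psi(\zeta)|\le\Psi(\operatorname{Re}\zeta)$ and $\Psi$ is convex on $\R$. By Vitali's theorem they tend to zero locally uniformly in $\mathbb C$. Take $\zeta=iu$.
\end{proof}

\subsection{Upper bounds}

The next lemma plays the role of the $L^2$ convolution estimate used in \cite{GIP}. It is Plancherel's theorem written in terms of Gaussian wave packets, and it loses no constant depending on $d$.

\begin{lemma}\label{dual}
Let $\Theta$ be a positive diagonal matrix, and put
$$k_\Theta(z,y)=\exp\Big(-\tfrac12|\Theta z|^2-\tfrac12|\Theta y|^2+z\cdot\Theta(\Id+\Theta^2)^{1/2}y\Big).$$
Let $S$ be a bounded random vector independent of $X$. If $|f|,|g|\le1$ and $g$ vanishes outside a set $\mathcal G$, then
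$$\big|\Ex f(X)g(S)e^{iX\cdot\Theta S}\big|\le\det(\Id+\Theta^2)^{1/4}\,e^{-\omega(\Theta^2)/2}\Big(\sup_{z\in\mathcal G}\Ex k_\Theta(z,S)\Big)^{1/2}.$$
Moreover, $\Ex k_\Theta(z,X)\le e^{-\omega(\Theta^2)}$ for all $z$.
\end{lemma}

\begin{proof}
The last assertion is \eqref{ext} with $A=\Theta^2$ and $v=\Theta(\Id+\Theta^2)^{1/2}z$. For the first, work in one dimension, with $\Theta=\theta$. Put $\lambda=\sqrt{1+\theta^2}-\theta$, $r^2=2\theta\sqrt{1+\theta^2}$, and
$$\phi_z(\xi)=\pi^{-1/4}\exp\big(\tfrac12\lambda\theta z^2-\tfrac12(\xi-rz)^2\big).$$
Evaluating the Gaussian integrals gives $\langle\phi_z,\phi_y\rangle=k_\theta(z,y)$ and
$$e^{i\theta zy}=(1+\theta^2)^{1/4}\sqrt{\frac\lambda{2\pi}}\iint\phi_z(\xi)\phi_y(\xi')e^{i\lambda\xi\xi'}\,d\xi\,d\xi'.$$
Take tensor products over the $d$ coordinates. By Plancherel's theorem, the expectation in the lemma is at most
$$\det(\Id+\Theta^2)^{1/4}\,\|\Ex f(X)\phi_X\|_{L^2}\,\|\Ex g(S)\phi_S\|_{L^2}$$
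in modulus. The squares of the two norms are at most $\sup_z\Ex k_\Theta(z,X)$ and $\sup_{z\in\mathcal G}\Ex k_\Theta(z,S)$, respectively.
\end{proof}

Since $\rho$ is even, we assume from now on that $\tau>0$.

\begin{lemma}\label{eccentric}
We have $\rho(\tau)\le\tau^{-K/2}$. If $\kappa\ge20$ and $\tau\le\kappa/2$, then $\rho(\tau)\le\exp(-cd\min(\tau^2,1))$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{dual} with $\Theta=\tau a$ and $S=X'$. Here $\Theta^2\in\mathcal C$ and $Q_{\Theta^2}=P:=Q+\tau^2Q^{-1}$. The determinant in Lemma \ref{dual} cancels the one in $W$. Since $\kappa(P)\le\kappa$ and $\Phi'\ge\gamma$, we get
$$\rho(\tau)\le m(P^{-1})^{K/2}\Big(\frac{\kappa(P)}\kappa\Big)^{\gamma d},\qquad\frac{\kappa(P)}\kappa=\Big(1+\frac{\tau^2}\kappa\Big)m(P^{-1}).$$
The first claim follows, because $m(P^{-1})\le\min(1,\frac1{2\tau})$.

If $1\le\tau\le\kappa/2$, then $\kappa(P)/\kappa\le\frac1{2\tau}+\frac\tau{2\kappa}\le\frac34$. Suppose that $\tau\le1$. The entries $a_i\ge\frac12$ account for at least half of $\tr a=d$, so
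$$m(P^{-1})=\frac1d\sum_i\frac{a_i}{1+\tau^2a_i^2}\le1-\frac{\tau^2}{10}.$$
Hence $\kappa(P)/\kappa\le1-\tau^2/20$ when $\kappa\ge20$.
\end{proof}

This proves Proposition \ref{core}(c), and also (d) when $Q$ is eccentric compared with $\tau$. In the remaining range we replace one of the two points by a sum of many independent points. For such a sum, \eqref{chain} is far from an equality.

\begin{lemma}\label{round}
If $\kappa\le d^K$, $\kappa\le20\max(1,\tau)$ and $\tau^2\ge1/d$, then
$$\rho(\tau)\le\exp\big(-c\min(\tau^2d,d^{1/10})\big).$$
\end{lemma}

\begin{proof}
Let $N$ be the least even integer with $N\ge\max(d^{9/10},\tau^{-2})$, so that $N\le d+2$. Put
$$\Theta=\sqrt N\,\tau a,\qquad A=\Theta^2\in\mathcal C,\qquad S=N^{-1/2}\sum_{j=1}^N(-1)^jX_j.$$
Since $\sqrt N\tau\ge\max(1,\tau)\ge\kappa/20$, we have $\Theta\ge b^{-1}/20\ge c\Id$. We apply H\"older's inequality in the first variable of the form defining $\rho$, expand the $N$th power, and condition on $S$. This gives
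\begin{equation}\label{holder}
\rho(\tau)^N\le\sup_{|g|\le1}\big|\Ex g(S)e^{iX\cdot\Theta S}\big|.
\end{equation}
We shall find a set $\mathcal G$ such that
\begin{equation}\label{goal}
\Prob(S\notin\mathcal G)\le e^{-cd},\qquad\sup_{z\in\mathcal G}\Ex k_\Theta(z,S)\le\det(\Id+A)^{-1/4}e^{-cd}.
\end{equation}
Given this, Lemmas \ref{sums} and \ref{dual} bound the right side of \eqref{holder} by $e^{-cd}$. Hence $\rho(\tau)\le e^{-cd/N}$, as required.

\emph{Step 1: the set $\mathcal G$.} Let $\epsilon$ and $\eta_0\le\frac18$ be small constants, to be chosen in Step 3. Put $n=\lceil\eta_0N\rceil$, $\eta=n/N\le2\eta_0$, $\beta=\sqrt\eta$ and $B=A_{1-\eta}\le2\cdot\Id$. To each $z\in\R^d$ associate
$$y=(\Id+\Theta^{-2})^{1/2}z,\qquad v=By,\qquad w=\frac v{(1-\beta)\sqrt N}.$$
The map $z\mapsto v$ is diagonal with entries in $[c,2]$, where $c$ does not depend on $\epsilon$ or $\eta_0$. Let $L=32d/N$, so that $1\le L\le d^{1/5}$. With $F=F_1$, define
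$$\mathcal G=\Big\{z:\ |z|^2\le4d,\quad F(\pm w)\le\epsilon L,\quad z\cdot(\Id-\Sigma)z\ge d/40\Big\}.$$
The vector $S$ is $1$-subgaussian, so the associated vector $w$ is $(L/d)$-subgaussian. By \eqref{subg} and Lemma \ref{typical}, $S$ violates the first two conditions with exponentially small probability.

For the third condition, note that $\Phi'(\log\kappa)=\gamma$, because $\kappa\le d^K$. By \eqref{Sigma}, $\Sigma_{ii}\le\frac34$ whenever $a_i\le10$. Let $\pi$ be the projection onto the other coordinates, of which there are at most $d/10$. By \eqref{chain} for the matrix $\frac14\Id$, and by \eqref{subg},
$$\Prob(|S|^2\le0.4d)\le e^{0.05d}(5/4)^{-d/4},\qquad\Prob(|\pi S|^2\ge0.3d)\le e^{-0.075d}\,2^{d/20}.$$
Both bounds are exponentially small. Outside these two events, $S\cdot(\Id-\Sigma)S\ge d/40$. This proves the first half of \eqref{goal}.

\emph{Step 2: the first $N-n$ summands.} Fix $z\in\mathcal G$. Completing the square,
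$$k_\Theta(z,S)=e^{|z|^2/2}\,e^{-\frac12(y-S)\cdot A(y-S)}.$$
Let $T$ be the contribution to $S$ of the last $n$ summands. We apply \eqref{chain} to $S-T$, conditionally on $T$. Using the identities $y\cdot A_1y=|z|^2$ and $B-A_1=\eta B^2(\Id+\eta B)^{-1}$, we obtain
$$\Ex k_\Theta(z,S)\le\det(\Id+A)^{-1/4}\,\frac J{J_0},$$
where
$$J=\Ex e^{v\cdot T-\frac12T\cdot BT},\qquad J_0=\det(\Id+\eta B)^{-1/4}\exp\big(\tfrac\eta2\,v\cdot(\Id+\eta B)^{-1}v\big).$$
Since $|v|^2\le16d$ and $B\le2\cdot\Id$,
\begin{equation}\label{J0}
\log J_0\ge\eta\big(\tfrac12|v|^2-\tfrac14\tr B-C\eta d\big).
\end{equation}

\emph{Step 3: the last $n$ summands.} By H\"older's inequality,
$$J\le\big(\Ex e^{v\cdot T/(1-\beta)}\big)^{1-\beta}\big(\Ex e^{-T\cdot BT/2\beta}\big)^\beta.$$
By independence and the definition of $\mathcal G$, the logarithm of the first factor is at most
$$(1-\beta)\,n\big(\tfrac12w\cdot\Sigma w+\epsilon L\big)\le\eta\big(\tfrac12v\cdot\Sigma v+C(\beta+\epsilon)d\big).$$
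By \eqref{chain} for $B/\beta\in\mathcal C$, the logarithm of the second factor is at most
$$-\tfrac\beta4\log\det(\Id+\beta B)\le\eta\big(-\tfrac14\tr B+C\beta d\big).$$
Together with \eqref{J0}, this gives
$$\log(J/J_0)\le\eta\big(-\tfrac12v\cdot(\Id-\Sigma)v+C(\beta+\epsilon)d\big).$$
On $\mathcal G$ we have $v\cdot(\Id-\Sigma)v\ge cd$. Neither this $c$ nor the constant $C$ above depends on $\epsilon$ or $\eta_0$. Choosing these two parameters small enough completes the proof of \eqref{goal}.
\end{proof}

Proposition \ref{core}(d) is trivial for $\tau^2<1/d$. If $\kappa\ge20$ and $\tau\le\kappa/2$, it follows from Lemma \ref{eccentric}. Otherwise $\kappa<20$ or $\kappa<2\tau\le d^K$, and Lemma \ref{round} applies. The proof of Proposition \ref{core} is complete.

\subsection{Proof of Theorem \ref{main} (i)}

\subsubsection{Restriction to a shell}

The estimates in this paragraph are used in both parts of the theorem. Let $\vartheta>0$ be small. It is chosen before $d$, and the terms $o(1)$ may now depend on it. By Proposition \ref{core}(a), Chebyshev's inequality and pigeonholing, there is $r\ge d/4$ such that the shell
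$$\Omega=\{x:\ \big||x|^2-r\big|\le\vartheta\sigma\}$$
has $\nu(\Omega)\ge c\vartheta$. Let $\nu'$ be the normalized restriction of $\nu$ to $\Omega$, and put
$$I=\{t>0:\ |t^2-2r|<\vartheta\sigma\},\qquad V_{t,u}(x,y)=\exp\Big(iu\,\frac{t^2-|x-y|^2}{2\sigma}\Big).$$
Write $R_{t,u}=V_{t,u}-e^{-u^2/2}$ and $R(u)=\sup_{t\in I}\|R_{t,u}\|_{\nu'}$.

The kernel $V_{t,u}$ equals $e^{iu\,x\cdot y/\sigma}$ times unimodular functions of $x$ and of $y$. On $\Omega\times\Omega$ the two kernels differ by at most $2\vartheta|u|$, provided $t\in I$. Put $U=\log(1/\vartheta)$. By Proposition \ref{core}(b),
\begin{equation}\label{shell}
R(u)\le2\vartheta|u|+o(1)\quad(|u|\le2U),\qquad\|V_{t,u}\|_{\nu'}\le C\vartheta^{-2}\rho(u/\sigma)\quad(u\in\R).
\end{equation}
Let $(\alpha,j)=(1/D,0)$ in part (i), and $(\alpha,j)=(1,2k-2)$ in part (ii). By Proposition \ref{core}(c) and (d),
\begin{equation}\label{tail}
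\int_{|u|\ge U}|u|^j\rho(u/\sigma)^\alpha\,du\le Ce^{-cU^2}+o(1).
\end{equation}
Indeed, the range $|u|\le\sigma d^K/2$ is covered by (d). The remaining range contributes at most $C\sigma^{j+1}d^{K(j+1-\alpha K/2)}$. This is $O(d^{-1/2})$ in part (i) and $O(d^{-k})$ in part (ii).

Now consider part (i). By \eqref{shell} and \eqref{tail},
$$\int_\R R(u)^{1/D}\,du\le CU(\vartheta U)^{1/D}+C\vartheta^{-2/D}e^{-cU^2}+o(1).$$
Choosing first $\vartheta$ and then $d_0(D)$, we may assume that
\begin{equation}\label{small}
\int_\R R(u)^{1/D}\,du\le\epsilon:=\frac1{6D^2}.
\end{equation}

\subsubsection{Upper bound}

Let $\chi_s(G)\le D$ and $\vec t\in I^{\mathcal E}$. Let the points $x^v$, $v\in\mathcal V$, be independent with law $\nu'$. For $\mathcal S\subset\mathcal E$, kernels $|H_e|\le2$ and functions $|f_v|\le1$, we claim that
\begin{equation}\label{count}
\Big|\Ex\prod_{v}f_v(x^v)\prod_{vw\in\mathcal S}H_{vw}(x^v,x^w)\Big|\le\prod_{e\in\mathcal S}2\,\|H_e\|_{\nu'}^{1/D}.
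\end{equation}
Let $\mathcal M\subset\mathcal S$ be an induced matching, and fix the points that it does not cover. Every edge outside $\mathcal M$ then involves at most one free point. So the left side is at most $2^{|\mathcal S|}\prod_{e\in\mathcal M}\|H_e\|_{\nu'}$. The geometric mean of these bounds over a partition of $\mathcal S$ into $D$ induced matchings is \eqref{count}.

Consider the random vector
\begin{equation}\label{xi}
\xi=\Big(\frac{t_{vw}^2-|x^v-x^w|^2}{2\sigma}\Big)_{vw\in\mathcal E}.
\end{equation}
Its characteristic function is $\varphi(\vec u)=\Ex\prod_eV_{t_e,u_e}$. By \eqref{count} and \eqref{small}, $\varphi$ is integrable. Hence $\xi$ has a bounded continuous density $p$.

\subsubsection{Lower bound}

Substitute $V_{t,u}=e^{-u^2/2}+R_{t,u}$ in the Fourier inversion formula and expand. This gives
$$p(0)=(2\pi)^{-|\mathcal E|/2}\sum_{\mathcal S\subset\mathcal E}\Lambda(\mathcal S),\qquad\Lambda(\mathcal S)=(2\pi)^{-|\mathcal S|/2}\int_{\R^{\mathcal S}}\Ex\prod_{e\in\mathcal S}R_{t_e,u_e}\,d\vec u,$$
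with $\Lambda(\emptyset)=1$. The weights $\Lambda(\mathcal S)$ are real, and they are multiplicative over the connected components of $\mathcal S$. By \eqref{count} and \eqref{small}, $|\Lambda(\mathcal S)|\le\epsilon^{|\mathcal S|}$.

We show that the sum is positive by Dobrushin's induction for polymer models \cite{Do}. For $\mathcal U\subset\mathcal V$, let $\Xi(\mathcal U)$ be the sum of $\Lambda(\mathcal S)$ over the sets $\mathcal S$ of edges with both endpoints in $\mathcal U$. We claim that
$$\Xi(\mathcal U)\ge\tfrac12\,\Xi(\mathcal U\setminus\{v\})>0\qquad\text{for all }v\in\mathcal U.$$
Assume this for smaller sets, noting that $\Xi(\emptyset)=1$. Sorting the sets $\mathcal S$ by the component that contains $v$, we have
$$\Xi(\mathcal U)=\Xi(\mathcal U\setminus\{v\})+\sum_{\mathcal T}\Lambda(\mathcal T)\,\Xi(\mathcal U\setminus\mathcal V(\mathcal T)).$$
Here $\mathcal T$ runs over the non-empty connected edge sets in $\mathcal U$ whose vertex set $\mathcal V(\mathcal T)$ contains $v$.

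If $|\mathcal T|=j$, then $\mathcal T$ has at most $j$ vertices besides $v$. The inductive hypothesis gives $0<\Xi(\mathcal U\setminus\mathcal V(\mathcal T))\le2^j\,\Xi(\mathcal U\setminus\{v\})$. Each such $\mathcal T$ is traced by a walk of length $2j$ from $v$, and all degrees are at most $D$, so there are at most $D^{2j}$ such sets. Since $\sum_{j\ge1}(2\epsilon D^2)^j=\frac12$, the claim follows. Hence $p(0)>0$.

\subsection{The non-degeneracy argument}

It remains to find a configuration with $\xi=0$ whose points are distinct. For $v\ne w$ and $\delta>0$, weight the law of the points by $e^{-|x^v-x^w|^2/\delta^2}$, and push it forward by $\xi$. Let $\varphi_\delta^{vw}$ be the characteristic function of the resulting measure.

The weight is an average of the products $e^{i\zeta\cdot x^v}e^{-i\zeta\cdot x^w}$ over a Gaussian $\zeta$. So \eqref{count} bounds $\varphi_\delta^{vw}$ by an integrable function independent of $\delta$. Since $\nu'$ has no atoms, $\varphi_\delta^{vw}\to0$ pointwise as $\delta\to0$. By dominated convergence, the densities of these measures tend to zero uniformly.

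Hence, for some $\delta>0$, the configurations with two points within $\delta$ of each other contribute at most $p(0)/2$ to the density of $\xi$. As $p$ is continuous, there are $\delta$-separated configurations in $E$ with $|\xi|$ arbitrarily small. By compactness there is one with $\xi=0$. Undoing the initial translation and dilation completes the proof of part (i). \qed

\subsection{Proof of Theorem \ref{main} (ii)}

We keep $\nu'$, $I$ and $U$ as above. For $1\le\ell\le k$, define $\xi$ by \eqref{xi} for the complete graph on $\ell+1$ vertices, with gaps in $I$, and let $\varphi$ be its characteristic function. We show by induction on $\ell$ that $\xi$ has a continuous density $p_\ell$, which is as close as we wish to the standard Gaussian density in the uniform norm, provided that $\vartheta$ is small and then $d$ is large. The argument adapts the edge deletion of \cite{IP}.

Fix a smooth function $0\le\chi\le1$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $p^T$ be the inverse Fourier transform of $\varphi(\vec u)\prod_e\chi(u_e/T)$. Change the cutoffs from scale $T$ to scale $2T$ one edge at a time. This writes $p^{2T}-p^T$, at any given point, as a sum of at most $k^2$ expectations of products of edge kernels. In each of them the kernels are of three kinds.
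\begin{itemize}
\item One edge $e_0$ carries a kernel whose norm $\|\cdot\|_{\nu'}$ is at most $\int_{T\le|u|\le4T}\|V_{t_{e_0},u}\|_{\nu'}\,du$.
\item The $2\ell-2$ edges that share one endpoint with $e_0$ carry kernels bounded by $CT$.
\item The other edges form a complete graph on $\ell-1$ vertices. Each of their kernels is a function of the corresponding coordinate $\xi_e$, with $L^1(\R)$ norm at most $C$. So the product of their absolute values has expectation at most $C\|p_{\ell-2}\|_\infty\le C$. If $\ell\le2$, there are no such edges.
\end{itemize}
Integrating first over the two endpoints of $e_0$ and using \eqref{shell}, we find for $T\ge U$ that
$$\|p^{2T}-p^T\|_\infty\le C\vartheta^{-2}\int_{T\le|u|\le4T}|u|^{2k-2}\rho(u/\sigma)\,du.$$
Sum over $T=U,2U,4U,\dots$ and apply \eqref{tail}. The functions $p^T$ converge uniformly along this sequence. Their limit $p_\ell$ is the density of $\xi$, and
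$$\|p_\ell-p^U\|_\infty\le C\vartheta^{-2}e^{-cU^2}+o(1).$$

Finally, replacing one kernel at a time gives $|\varphi(\vec u)-e^{-|\vec u|^2/2}|\le\sum_eR(u_e)$. By \eqref{shell}, $p^U$ differs from the standard Gaussian density by at most $C\vartheta U^{k^2+1}+Ce^{-cU^2}+o(1)$. Since $U=\log(1/\vartheta)$, the induction is complete.

In particular $p_k(0)>0$. So $0$ lies in the image of the compact set $E^{k+1}$ under $\xi$. The corresponding points are distinct, because all the gaps are positive. \qed

\section{Concluding remarks}

The argument relies on concentration of measure, and it is confined to large $d$. We have not computed $d_0$ or $d_1$, and Corollary \ref{cor} says nothing when $d\le2C(\Delta)$. Odd necklaces in the plane, and the corners in $\R^3$ discussed in \cite{GIP}, are beyond its reach.

The additive constants in Theorem \ref{main} are unlikely to be optimal. The decay $|\tau|^{-K/2}$ in Proposition \ref{core}(c) is half the exponent that an isotropic Gaussian would give. This is the price of allowing $Q$ to be eccentric, which we need in order to handle sets that lie close to a subspace. The dependence on the degree in part (i) is quadratic, because \eqref{count} exploits cancellation only along an induced matching. Part (ii) and Theorem \ref{ip} suggest that it should be linear.

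The interval $I$ has relative length of order $d^{-1/2}$, the scale of the fluctuations in the central limit theorem. The simplices that we obtain are therefore regular or nearly so. Even for the equilateral triangle we do not know whether the threshold is exactly $\frac d2$ for all large $d$.

\end{document}
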